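\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\ii}{\mathfrak i}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\title{Representation Growth of Arithmetic Groups\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
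Let $\Gamma$ be an $S$-arithmetic subgroup of a simply connected absolutely almost simple group over a global function field. By work of Lubotzky and Martin, completed by García Rodríguez, the weak Congruence Subgroup Property implies that $\Gamma$ has Polynomial Representation Growth.

In section 2 we prove the converse, which Lubotzky and Martin conjectured. As in characteristic $0$, this uses the Margulis--Platonov description of normal subgroups. In sections 3 and 4 we show that the degree of growth is at most $2$, for every group and in every positive characteristic. The constant $2$ is optimal.
\end{abstract}

\section*{Introduction}

For a group $\Gamma$, let $r_n(\Gamma)$ count its irreducible complex representations of dimension $n$ with finite image, continuous if $\Gamma$ is profinite. Put
\[
R_n(\Gamma)=\sum_{i\le n}r_i(\Gamma),\qquad \zeta_\Gamma(s)=\sum_{n\ge1}r_n(\Gamma)n^{-s}.
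\]
Let $\alpha(\Gamma)$ be the abscissa of convergence of $\zeta_\Gamma$. Polynomial Representation Growth (PRG) means that $\alpha(\Gamma)<\infty$. In that case $R_n(\Gamma)=O(n^{\alpha(\Gamma)+\varepsilon})$ for every $\varepsilon>0$.

Throughout, $k$ is a global field of characteristic $p>0$ and $S$ is a finite non-empty set of places. The $k$-group $G$ is connected, simply connected, absolutely almost simple, and isotropic at each place of $S$. We put $\Gamma=G(\OO_S)$. Semisimple groups reduce to this case by taking products and restricting scalars. Deleting anisotropic places from $S$ does not change the commensurability class of $\Gamma$. The weak Congruence Subgroup Property (wCSP) is the finiteness of the congruence kernel $C=C(G,S)$.

\begin{theorem*}[Lubotzky and Martin \cite{LM}, García Rodríguez \cite{GR}]
If $G$ has wCSP with respect to $S$, then $\Gamma$ has PRG.
\end{theorem*}

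Types $A_1$ and $C_m$ in characteristic $2$ were excluded in \cite{LM}, and the main theorem of \cite{GR} includes them. Two questions remain: what is the degree of growth, and does the converse hold?

\subsubsection*{The Degree of Growth}

The proofs in \cite{LM,GR} give a degree that depends on $G$. In characteristic $0$, Aizenbud and Avni \cite{AA1,AA2} obtained an absolute bound from the rational singularities of representation varieties. It was lowered to $2$ by Budur \cite{Bu} for $\SL_n$ and by Herbig, Schwarz and Seaton \cite{HSS} for all types. These arguments need characteristic $0$. In positive characteristic the abscissa is known for $\SL_2(\F_q[[t]])$ \cite{Ja,HaSt,HaSi} and for type $A_2$ with $p>3$ \cite{OPS}. We know of no earlier absolute bound valid for all $p$.

\begin{mainthm}\label{A}
The series $\zeta_K(2)$ converges for every place $v$ and every compact open subgroup $K$ of $G(k_v)$. Moreover
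\[
\alpha\bigl(G(\widehat\OO_S)\bigr)\le 2,
\]
with equality if $G$ has type $A_1$. In particular, wCSP implies $\alpha(\Gamma)\le2$.
\end{mainthm}

The bound is attained, for example, by $\SL_2(\F_q[t,t^{-1}])$, which has wCSP by \cite{Se}. We do not determine the exact abscissa in the other types.

As in \cite{AA1}, we interpret $\zeta_K(2)$ through the distribution of commutators. We bound it by an integral of the Jacobian ideal of the commutator map. This idea is due to Glazer, Hendel and Sodin \cite{GHS} in characteristic $0$; see also \cite{AAGKS}. For split groups the integral is a sum over coadjoint orbits, which we estimate directly. For the other forms we show that integrability descends along finite extensions of local fields of characteristic $p$ (Lemma \ref{descent}). This replaces resolution of singularities. For earlier integrability results over such fields see \cite{GH}.

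\subsubsection*{The Converse}

Let (MP) be the Margulis--Platonov conjecture for $G$, recalled in section 1. Assuming it, Lubotzky and Martin proved that PRG implies wCSP over number fields. They conjectured the same in positive characteristic and obtained partial results \cite{LM}.

\begin{mainthm}\label{B}
Suppose that (MP) holds for $G$. If $\Gamma$ has PRG, then $C(G,S)=1$.
\end{mainthm}

The theorem includes the anisotropic groups of type $A$, for which Serre's conjecture on the congruence kernel is open. The property (MP) has long been known outside anisotropic outer forms of type $A$ (see \cite{PR2}). A proof for all groups over function fields is given in the recent preprint \cite{OAI}. We keep (MP) as a visible hypothesis; granting \cite{OAI}, it always holds. Theorem \ref{A} does not use it.

\begin{corollary*}
Under (MP) the following are equivalent:
\begin{center}
i) $C(G,S)=1$;\quad ii) $G$ has wCSP;\quad iii) $\Gamma$ has PRG;\quad iv) $\alpha(\Gamma)\le2$.
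\end{center}
Thus the abscissa of $\Gamma$ is either at most $2$ or infinite.
\end{corollary*}

\section{Preliminaries}

\subsubsection*{Subgroups of finite index}
If $\Gamma'$ has index $m$ in a profinite group $\Gamma$, Frobenius reciprocity gives
\begin{equation}\label{index}
R_n(\Gamma)\le mR_n(\Gamma'),\qquad R_n(\Gamma')\le mR_{mn}(\Gamma).
\end{equation}
Hence the convergence of $\zeta(s)$ at a given $s>0$ is a commensurability invariant. The zeta function of a product of profinite groups is the product of their zeta functions.

\subsubsection*{The congruence kernel}
By strong approximation there is an exact sequence
\[
1\to C\to\widehat G\to\overline G=G(\mathbb A_S)\to1 .
\]
Here $G(k)$ is dense in the locally compact group $\widehat G$, and $\widehat\Gamma$ is the preimage of $G(\widehat\OO_S)$. Let $\mathcal A$ be the finite set of places where $G$ is anisotropic. The property (MP) says that each noncentral normal subgroup of $G(k)$ is the preimage of an open normal subgroup of $\prod_{v\in\mathcal A}G(k_v)$.

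We use the following known results. The first two assume (MP).
\begin{itemize}
\item[(K1)] We have $C=\overline{[\widehat G,C]}$. Indeed, $C/\overline{[\widehat G,C]}$ is dual to the metaplectic kernel, which is trivial when $S$ contains a nonarchimedean isotropic place (\cite{PR1}; see \cite[Theorem 3]{PR2}).
\item[(K2)] If $T\supseteq\mathcal A$ is a finite set of places, the congruence kernel for the complement of $T$ is trivial \cite{PR1,PR3}.
\item[(K3)] If $v\notin\mathcal A$, then $G(k_v)$ is perfect, has no nontrivial finite quotient, and is generated by the unipotent radicals of its proper parabolic subgroups \cite[Chapter I]{Ma}. In particular it is generated by \emph{contracted} elements, that is, elements $h$ with $a^nha^{-n}\to1$ for some $a\in G(k_v)$.
\end{itemize}

\subsubsection*{Measures on analytic varieties}
Let $F$ be a local field with ring of integers $\OO$. Let $\psi:Y\to Y'$ be a morphism of smooth affine $F$-varieties with given frames of their tangent bundles. The frames define measures on $Y(F)$ and $Y'(F)$. Let $J(y)$ be the largest absolute value of a minor of size $\dim Y'$ of $d\psi_y$.

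\begin{lemma}\label{jac}
Let $\Omega\subseteq Y(F)$ be compact. If $A\subseteq\Omega$ is measurable and $J^{-1}$ is integrable on $A$, then the image under $\psi$ of the measure on $A$ has a density $\phi_A$, and
\[
\|\phi_A\|_2^2\le c\int_AJ^{-1}
\]
with $c$ independent of $A$. If $Y$ and its frame come from a smooth closed subscheme of $\mathbb A^N_\OO$ and $\Omega=Y(\OO)$, then $c$ depends only on $N$ and on the degrees of the equations of $Y$ and $\psi$.
\end{lemma}
\begin{proof}
The differentials of the ambient coordinates span the cotangent spaces. So we can cut $A$ into boundedly many pieces, on each of which $\psi$ is completed by $\dim Y-\dim Y'$ ambient coordinates $u$ to a map $\Psi=(\psi,u)$ with Jacobian comparable to $J$. In the integral case the Jacobian has absolute value $J$.

By Bézout's theorem, the fibres of $\Psi$ in $\{J\ne0\}$ have bounded cardinality. The density of the image of a piece under $\Psi$ is comparable to $\sum_{\Psi(y)=z}J(y)^{-1}$. By Cauchy--Schwarz and change of variables, its square has integral $O(\int_AJ^{-1})$. Now integrate out $u$, which ranges over a bounded set, and apply Cauchy--Schwarz again.
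\end{proof}

\section{The Congruence Subgroup Problem}

In this section we assume (MP) and prove Theorem \ref{B}. As in the characteristic $0$ arguments of \cite{Lu,LM}, we study the action of $\overline G$ on the simple quotients of $C$. The first lemma, in the spirit of the centrality criteria of \cite{PR3}, shows that infinitely many places must act. The second shows that two places acting together already produce too many representations.

\begin{lemma}\label{many}
Let $D\subseteq C$ be closed and normal in $\widehat G$, and put $E=\widehat G/D$ and $M=C/D$. Suppose that for almost every $v$ the image in $\overline G$ of the centralizer of $M$ in $E$ contains $G(k_v)$. Then $M=1$.
\end{lemma}
\begin{proof}
Choose a finite non-empty set $T\supseteq\mathcal A$, disjoint from $S$, which contains the exceptional places. Write $\overline G=H\times G_T$ with $G_T=\prod_{v\in T}G(k_v)$. Let $Z$ be the centralizer of $M$ in the preimage of $H$, and let $N=\overline{[Z,Z]}$. Both are normal in $E$. The map $E\to\overline G$ is closed because $M$ is compact. So $Z$ maps onto $H$, and by (K3) so does $N$.

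Thus $E/N$ is an extension of $G_T$ by $M/(M\cap N)$. The preimage in $E/N$ of $\prod_{v\in T}G(\OO_v)$ is an open profinite subgroup. The elements of $G(k)$ that are integral at $T$ are dense in it. By (K2) it maps isomorphically onto $\prod_{v\in T}G(\OO_v)$. Hence $M\subseteq N$.

If $x\in E$ lies over $G_T$, then $z\mapsto[x,z]$ is a continuous homomorphism from $Z$ to the abelian group $Z\cap M$. It vanishes on $N$, so $x$ centralizes $M$. These elements $x$ generate $E$ together with $Z$, so $M$ is central. By (K1), $M=1$.
\end{proof}

Let $\Sigma$ be a finite simple quotient of $C$. If $\Sigma=\F_l$, put $W=\Hom(C,\F_l)$, the space of continuous homomorphisms. If $\Sigma$ is nonabelian, let $I$ be the set of open normal subgroups of $C$ with quotient isomorphic to $\Sigma$, and put $W=\mathbb Q[I]$. In both cases $\overline G$ acts on $W$ by conjugation.

\begin{lemma}\label{two}
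Suppose that $\Gamma$ has PRG. Let $v_1,v_2\notin S$ be distinct places and let $h_i\in G(k_{v_i})$ be contracted. Then $(h_1-1)(h_2-1)W=0$.
\end{lemma}
\begin{proof}
Otherwise $(h_1-1)(h_2-1)\chi\ne0$ for some $\chi\in W$ given by an epimorphism $C\to\Sigma$. Choose an open normal subgroup $O$ of $\widehat\Gamma$ such that $O\cap C$ lies in the kernel. The epimorphism then extends to $OC$. So it extends to the preimage of a compact open subgroup $U=\prod_v U_v$ of $G(\widehat\OO_S)$, and $U$ fixes $\chi$.

Let $a_i$ contract $h_i$. Replacing $a_i$ by a power, we may assume that $a_i^nh_ia_i^{-n}\in U$ for all $n\ge1$. For $\mathbf n\in\mathbb Z^2$ put
\[
a^{\mathbf n}=a_1^{n_1}a_2^{n_2},\qquad T_{\mathbf n}=a^{\mathbf n}(h_1-1)(h_2-1)a^{-\mathbf n}.
\]
Then $T_{\mathbf n}a^{\mathbf n'}\chi=a^{\mathbf n'}T_{\mathbf n-\mathbf n'}\chi$. This is nonzero if $\mathbf n=\mathbf n'$. It is zero if $n_1>n_1'$ or $n_2>n_2'$, because the two places commute. Given a linear relation among the $a^{\mathbf n}\chi$, apply $T_{\mathbf n}$ for an $\mathbf n$ that is maximal in its support. This shows that the vectors $a^{\mathbf n}\chi$ are linearly independent.

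Let $U(m)=\bigcap_{0\le n_1,n_2<m}a^{\mathbf n}Ua^{-\mathbf n}$. Its index in $U$ is at most
\[
\prod_{i=1}^2\,[U_{v_i}:U_{v_i}\cap a_iU_{v_i}a_i^{-1}]^m=e^{O(m)}.
\]
The $m^2$ corresponding translates of our epimorphism all extend to the preimage of $U(m)$ in $\widehat\Gamma$. By independence, they map this preimage onto $\Sigma^{m^2}$. The latter group has at least $\binom{m^2}{m}\ge m^m$ irreducible representations of dimension at most $|\Sigma|^m$. By \eqref{index}, $R_N(\Gamma)\ge m^me^{-O(m)}$ for some $N=e^{O(m)}$. This contradicts PRG.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose $C\ne1$, and let $\Sigma$ and $W$ be as above. All places below lie outside $S\cup\mathcal A$.

Let $\Sigma$ be abelian. If every $G(k_v)$ acts trivially on $W$, put $W'=W$. If $G(k_{v_1})$ acts nontrivially, put $W'=\sum(h-1)W$, summed over the contracted elements $h$ of $G(k_{v_1})$. By (K3) and Lemma \ref{two}, $W'$ is a nonzero $\overline G$-submodule on which almost every $G(k_v)$ acts trivially. This contradicts Lemma \ref{many}, applied to the annihilator $D$ of $W'$.

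Let $\Sigma$ be nonabelian and take $\chi\in I$. If $h_1$ and $h_2$ both move $\chi$, then
\[
h_1h_2\chi-h_1\chi-h_2\chi+\chi\ne0\quad\text{in }\mathbb Q[I].
\]
So at most one $G(k_v)$ moves $\chi$. The others, being normal in $\overline G$, fix the orbit $I'=\overline G\chi$ pointwise. Let $D$ be the intersection of the members of $I'$, so that $M=C/D\cong\Sigma^{I'}$. By (K3), these groups $G(k_v)$ map trivially to the outer automorphism group of each factor. Their preimages therefore act on $M$ by inner automorphisms, so the hypothesis of Lemma \ref{many} holds. This is again a contradiction.
\end{proof}

\section{Representation Growth of the Local Factors}

\subsection{The commutator map}

Let $\g$ be the Lie algebra of $G$ and let $d=\dim G$. Let $\Delta(x,y)$ be the tuple of $d\times d$ minors of
\[
(\Ad x-1,\ \Ad y-1):\g\oplus\g\to\g .
\]
Over a local field, $|\Delta|$ denotes the largest of their absolute values. On a compact set, a change of basis alters $|\Delta|$ by a bounded factor. Given an integral model, we use an integral basis.

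\begin{lemma}\label{comm}
\begin{itemize}
\item[i)] If $K\le G(k_v)$ is compact open and $|\Delta|^{-1}$ is integrable on $K^2$, then $\zeta_K(2)<\infty$.
\item[ii)] For almost every $v$, with $K=G(\OO_v)$ and a constant $c$ independent of $v$,
\[
\zeta_K(2)\le\zeta_{G(\F_v)}(2)+c\int_{K^2\cap\{|\Delta|<1\}}|\Delta|^{-1}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
In left invariant frames, the differential of $(x,y)\mapsto xyx^{-1}y^{-1}$ is
\[
(X,Y)\mapsto\Ad(yx)\bigl((\Ad y^{-1}-1)X-(\Ad x^{-1}-1)Y\bigr).
\]
So the function $J$ of Lemma \ref{jac} is $|\Delta|$, up to a bounded factor. By Schur orthogonality, $\iint\rho(xyx^{-1}y^{-1})\,dx\,dy=(\dim\rho)^{-2}\mathrm{Id}$ for every irreducible $\rho$. Plancherel's formula gives $\zeta_K(2)=\|\phi_{K^2}\|_2^2$, and i) follows from Lemma \ref{jac}.

For ii), the model is smooth and semisimple at almost every $v$. The volume $|G(\F_v)|q_v^{-d}$ of $K$ is bounded above and below independently of $v$. On $A=\{|\Delta|=1\}$ the commutator map is smooth modulo the maximal ideal. By Hensel's lemma $\phi_A$ factors through $G(\F_v)$. So at every $\rho$ which does not factor through $G(\F_v)$, the Fourier coefficient of $\phi_{K^2}$ equals that of $\phi_{K^2\setminus A}$. Apply Lemma \ref{jac} to $K^2\setminus A$.
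\end{proof}

\subsection{Chevalley groups}

In this subsection $G$ is a simply connected simple Chevalley group with root system $\Phi$. We put $\OO=\F_q[[t]]$, $F=\F_q((t))$ and $K=G(\OO)$, and $\g$ is the Lie algebra over $\OO$. We assume that $q$ is large in terms of $\Phi$. Constants implied by $\ll$ may depend on $q$, but the positive exponents $\delta,\delta',\varepsilon$ do not.

\begin{theorem}\label{split}
There is $\delta>0$ such that $|\Delta|^{-1-\delta}$ is integrable on $K^2$.
\end{theorem}

Let $M$ be a representation of $G$ on a free $\OO$-module of finite rank, and put $M^\vee=\Hom_\OO(M,F/\OO)$. The \emph{level} $\ell(\xi)$ of an element of $M^\vee$ or $F/\OO$ is the least $m\ge0$ with $t^m\xi=0$. Let $\Xi_M(x,y)\subseteq M^\vee$ be the submodule fixed by $x$ and $y$. Then $|\Xi_\g|=|\Delta|^{-1}$. For Haar random $x,y\in K$, the expected number of elements of level $m$ in $\Xi_M$ is
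\[
Z_m(M)=\sum_{\ell(\xi)=m}|K\xi|^{-2}.
\]
We say that $M$ \emph{decays} if $Z_m(M)\ll q^{-\delta m}$ for some $\delta>0$.

\begin{lemma}\label{decay}
\begin{itemize}
\item[i)] $M$ decays if and only if $|\Xi_M|^{1+\delta'}$ is integrable for some $\delta'>0$.
\item[ii)] If $M'\oplus M/M'$ decays for a subrepresentation $M'$ with free quotient, then $M$ decays.
\item[iii)] If $M$ decays, then $\sum_\xi|K\xi|^{-2+2\varepsilon}<\infty$ for some $\varepsilon>0$.
\item[iv)] $|K\xi|\gg|\g\xi|$ for $\xi\in M^\vee$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $r$ be the rank of $M$. If $|\Xi_M|\ge q^i$, its elements of level less than $i/r$ form a proper subgroup. So at least $q^i/2$ of its elements have level at least $i/r$. If $M$ decays, this event has probability $\ll q^{-i-\delta i/r}$. Conversely, an element of level $m$ forces $|\Xi_M|\ge q^m$. This proves i). Part ii) follows from $|\Xi_M|\le|\Xi_{M'}||\Xi_{M/M'}|$, and iii) from $|K\xi|\le q^{r\ell(\xi)}$.

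For iv), lift $\xi$ to an $F$-valued form $\tilde\xi$. Suppose that $X\mapsto X\tilde\xi$ has $s$ elementary divisors of absolute value greater than $1$. The product of these absolute values is $|\g\xi|$, and it is the largest absolute value of an $s\times s$ minor. Let $\psi$ consist of the corresponding $s$ coordinates of $g\mapsto g\tilde\xi$. Let $A$ be the set of $g\equiv1\bmod t$ that fix $\xi$. Then $J=|\g\xi|$ on $A$, and $\psi(A)$ lies in a unit polydisc. Lemma \ref{jac} gives $\vol(A)^2\le\|\phi_A\|_2^2\ll\vol(A)/|\g\xi|$.
\end{proof}

So we must prove that $\g$ decays. We choose a parabolic subgroup $P$ with unipotent radical $U$, and a $P(\OO)$-stable class of \emph{generic} elements. It will contain a proportion $\gg1$ of each $K$-orbit, so that it suffices to sum over generic elements.

Let $X$ be the set of generic elements with given values of some invariants. Suppose that $U(\OO)$ acts by translations on a block of $e$ coordinates, and transitively on its $q^{je}$ possible values. Let $X_0\subseteq X$ be the subset where this block vanishes, and let $H\le P(\OO)$ preserve $X_0$. Then $|K\xi|\ge q^{je}|H\xi|$ on $X_0$, and therefore
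\begin{equation}\label{slice}
\sum_{\xi\in X}|K\xi|^{-2}\le q^{-je}\sum_{\xi\in X_0}|H\xi|^{-2}.
\end{equation}
We bound $|H\xi|$ by repeated use of the inequality $|H\xi|\ge|H\pi(\xi)|\,|H'\xi|$, valid when $\pi$ is equivariant and $H'\le H$ fixes $\pi(\xi)$.

\begin{proof}[Proof of Theorem \ref{split}]
We argue by induction on the rank, through a series of claims.

\begin{claim}
$\g$ decays if $(\Phi,p)$ is none of $(A_1,2)$, $(B_n,2)$, $(C_n,2)$, $(F_4,2)$, $(G_2,3)$.
\end{claim}
Let $\theta$ be the highest root. Its coroot gives a grading $\g=\bigoplus_{|i|\le2}\g_i$ and a parabolic subgroup $P$. Put $e=\operatorname{rank}\g_1$. The roots orthogonal to $\theta$ generate a simply connected semisimple group $G'$, with Lie algebra $\g'$ and $K'=G'(\OO)$.

Call $\xi$ of level $m$ generic if $\ell(\xi(e_\theta))=m$. Since $G$ is simply connected, the conjugates of $e_\theta$ span $\g$ modulo $t$. As $q$ is large, each orbit contains a generic element. Whether $g\xi$ is generic depends only on $g$ modulo $t$, so generic elements form a proportion $\gg1$.

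The hypothesis on $p$ has three consequences: the bracket $\g_1\times\g_1\to\g_2$ is perfect, the image of the maximal torus under $\theta$ has index at most $2$ in $\OO^\times$, and $\theta(h)$ is a unit for some $h$ in the Cartan subalgebra. So \eqref{slice} applies to the block $\xi|_{\g_1}$, with $j=m$.

On $X_0$, the torus moves $\xi(e_\theta)$ through $\gg q^m$ values. Next $K'$ fixes $\xi(e_\theta)$ and moves $\xi'=\xi|_{\g'}$. Finally the root group $U_\theta$ fixes both and moves $\xi(h)$ through $q^m$ values. Thus $|H\xi|\gg q^{2m}|K'\xi'|$. Unless $\Phi=A_n$ with $n\ge2$, an element of $X_0$ has $e+3$ coordinates besides $\xi'$. By induction,
\[
Z_m(\g)\ll q^{-me}q^{m(e+3)}q^{-4m}\sum_{\xi'}|K'\xi'|^{-2}\ll q^{-m}.
\]
For $\SL_n$ with $n\ge3$ there is one more coordinate, which costs a factor $q^m$. Here we also use the torus $\operatorname{diag}(a^{n-2},a^{-2},\dots,a^{-2},a^{n-2})$. It acts trivially on $\g_0$ and $\g_2$, and by $a^{\pm n}$ on $\g_{-1}$. On $X_0$ the group $U_\theta$ fixes $\xi|_{\g_{-1}}$. So our bound for $|H\xi|$ gains a factor $\gg q^{w/n}$, where $w=\ell(\xi|_{\g_{-1}})$. The average of $q^{-2w/n}$ over $\xi|_{\g_{-1}}$ is $\ll q^{-2m/n}$. Hence $Z_m(\g)\ll q^{-2m/n}$.

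\begin{claim}
$\g$ decays for $(G_2,3)$ and $(F_4,2)$.
\end{claim}
By Lemma \ref{decay} iv) we may replace $|K\xi|$ by $|\g\xi|$. Part i) of that lemma holds, with the same proof, for the submodule $\Xi(X,Y)$ killed by two random elements of $\g$.

Let $\ii$ be the ideal generated by the short root vectors. The special isogeny \cite[\S10]{St} shows that $\ii\cong\g/\ii\cong\mathfrak s$. Here $\mathfrak s$ is the simply connected algebra of type $A_2$, respectively $D_4$, modulo its centre. It has rank $7$, respectively $26$, as an $\OO$-module.

It suffices to prove decay for $\mathfrak s$. Indeed, if $X$ is uniform in a coset of $\ii$, it kills a given $\eta\in\ii^\vee$ with probability at most $|\ii\eta|^{-1}$. So, by the proof of Lemma \ref{decay} i), the $(1+\delta')$-th moment of $|\Xi_\ii|$ conditional on the images of $X,Y$ in $\g/\ii$ is uniformly bounded. Now use $|\Xi_\g|\le|\Xi_\ii||\Xi_{\g/\ii}|$.

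Use the notation of Claim 1 for $A_2$ or $D_4$. Let $\eta\in\mathfrak s^\vee$ be generic of level $m$, with $\eta|_{\g_1}=0$. Apply $\OO h+\g_1+\g'+\g_2$ to $\eta$, and evaluate the result successively on $\g_2,\g_1,\g_{-1}$ and $h$. The resulting system is block triangular, so
\[
|\mathfrak s\eta|\ge q^{(e+2)m}\,|\g'\eta_-|,\qquad \eta_-=\eta|_{\g_{-1}}.
\]
For $A_2$ we have $e=2$, and the sum at level $m$ is $\ll q^{7m-8m}$.

For $D_4$ we have $e=8$, and $\g'=\mathfrak{sl}_2^3$ acts on $\g_{-1}$ as on the tensor product of the three natural modules. A nonzero tensor over $\F_q$ has, after applying the Weyl group, a nonzero highest coefficient. Its images under the three lowering operators and one coroot are then independent. So $|\g'\eta_-|\ge q^{4\ell(\eta_-)}$. There are $10$ coordinates outside $\g_{\pm1}$, and the sum at level $m$ is
\[
\ll q^{8m}q^{10m}q^{-20m}\sum_{\ell(\eta_-)\le m}q^{-8\ell(\eta_-)}\ll(m+1)q^{-2m}.
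\]

\medskip
From now on $p=2$. We shall use the following fact, which follows by factoring the polynomial: for $a,b,c\in F/\OO$,
\begin{equation}\label{quad}
\vol\{y\in\OO: ay^2+by=c\}\ll q^{-\max(\ell(a)/2,\ \ell(b))}.
\end{equation}

\begin{claim}
$\mathfrak{sl}_2$ decays.
\end{claim}
The elements of $\mathfrak{sl}_2^\vee$ are the quadratic forms $Q=bx^2+\tau xy+cy^2$ with coefficients in $F/\OO$. Let $m=\ell(Q)$ and $i=\ell(\tau)$. Call $Q$ generic if $\ell(b)=m$, and put
\[
m'=\min_{a\in\OO}\max\bigl(i,\ell(c+a^2b)\bigr).
\]
There are $\ll q^{i+(3m+m')/2}$ generic forms with given $i\le m'\le m$. After a unipotent substitution, either $\ell(c)\le i=m'$, or $\ell(c)=m'>i$ and $m'\not\equiv m\bmod2$.

Suppose that $g\equiv1\bmod t$ fixes $Q$ and has first column $(1+x,y)$. Lift the coefficients to $F$. Then
\[
|bx^2+cy^2+\tau(1+x)y|\le1 .
\]
We claim that $|bx^2|\le\max(1,q^{2i-m'})$. In the first case this is clear. In the second case $|bx^2+cy^2|=\max(|bx^2|,|cy^2|)$, by parity, and this is at most $\max(1,q^i|y|)$. Hence $|y|\le\max(q^{-m'/2},q^{i-m'})$, and the bound follows.

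For each $x$, by \eqref{quad}, $y$ lies in a set of volume $\ll q^{-\max(i,m'/2)}$. So the first column lies in a set of volume $\ll q^{-(m+m')/2}$. Given the first column, \eqref{quad} confines the second to a set of relative volume $\ll q^{-\max(i,m/2)}$. These forms therefore contribute $\ll q^E$ to $Z_m$, where
\[
E=i+\tfrac12(m-m')-\max(2i,m)\le-m/4 .
\]

\medskip
It remains to treat $B_n$ and $C_n$ for $n\ge2$. Let $\ii$ be the ideal generated by the short root vectors. Put $M_n=\ii\oplus\g/\ii$, and $M_1=\mathfrak{sl}_2$. By Lemma \ref{decay} ii), it suffices to show that $M_n$ decays. We do so by induction on $n$.

Let $V=\OO^{2n}$ have symplectic form $\omega$ and symplectic basis $e_1,f_1,\dots,e_n,f_n$. Below, $B$ denotes an $F/\OO$-valued alternating form on $V$ modulo multiples of $\omega$. We put $j=\ell(B)$ and $\beta=B(e_1,e_2)$.
\begin{itemize}
\item In type $C_n$, $\g^\vee$ is the module of $F/\OO$-valued quadratic forms on $V$. An element of $M_n^\vee$ is a pair $(B,Q)$, where $Q$ is a quadratic form whose polar form is a multiple $\tau\omega$.
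\item In type $B_n$, $\ii$ is the natural module. It is spanned by the short root vectors $e_i,f_i$ and a central element $z$, and $V=\ii/\OO z$. An element of $M_n^\vee$ is a pair $(B,\lambda)$ with $\lambda\in\ii^\vee$.
\end{itemize}
Let $P$ be the stabilizer of $\Lambda=\langle e_1,e_2\rangle$, and let $V'=\langle e_i,f_i:i\ge3\rangle$. The centre $Z$ of $U$ fixes $\Lambda$ and $V'$. It acts on $V$ by
\[
f_l\mapsto f_l+X_{1l}e_1+X_{2l}e_2\qquad(l=1,2),
\]
with $X$ symmetric. In type $C$ the matrix $X$ is arbitrary. In type $B$ we have $X_{ll}=a_l^2$ with $a_l$ arbitrary, and the image of $f_l$ in $\ii$ has the further term $a_lz$.

In type $B$, call $(B,\lambda)$ generic if $\ell(\beta)=j$ and $\ell(\lambda|_\Lambda)=\ell(\lambda)$. These are non-empty Zariski open conditions on $g$ modulo $t$, so they hold on a proportion $\gg1$ of each orbit.

In type $C$, let $R=\{a^2:a\in\OO\}$. Then $F/\OO\cong(\operatorname{Frac}R/R)^2$ as an $R$-module. The form $Q$ is additive on $\Lambda$, so $N=Q(\Lambda)$ is an $R$-submodule. Write $N\cong R/t^{2u}\oplus R/t^{2u'}$ with $u\ge u'$. Call $(B,Q)$ generic if $\ell(\beta)=j$ and $t^{2c}Q(V)\subseteq N$, where $c$ is the following constant.

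\begin{claim}
There is $c$, depending only on $n$ and $q$, such that a proportion $\gg1$ of each orbit is generic.
\end{claim}
An alternating form that vanishes on all isotropic planes is a multiple of $\omega$. So the condition on $\beta$ holds on some coset of the first congruence subgroup.

Lift $Q$ to an $F$-valued form $\tilde Q$ with polar form $\tilde\tau\omega\ne0$. Its values span an $R$-lattice $\tilde N$ of rank $2$. Let $D(g)\in R$ be the determinant of $(\tilde Q(ge_1),\tilde Q(ge_2))$ in a basis of $\tilde N$.

We first show that $D$ takes a unit value. It suffices to find two orthogonal vectors whose values are independent in $\tilde N/t^2\tilde N$, and to take a primitive isotropic plane containing them. Write $V$ as the orthogonal sum of the planes $V_i=\langle e_i,f_i\rangle$. If no such pair can be taken from two different planes, then the values in $\tilde N/t^2\tilde N$ vanish on all planes but one, say $V_1$. Choose $x,y\in V_1$ with independent values, and $x',y'\in V_2$ with $\omega(x',y')=\omega(x,y)$. Then $x+x'$ and $y+y'$ will do.

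The function $D$ is a polynomial of degree at most $4$ in the $R$-coordinates of the entries of $g$. Such functions on $K$ lie in a finite dimensional space over $\operatorname{Frac}R$. No nonzero one vanishes on a set of positive measure, since the Weil restriction of $G$ to $\operatorname{Frac}R$ is smooth and connected. By compactness of the unit sphere of this space, $|D|\gg1$ on a subset of measure $\gg1$ of each coset. This proves the claim.

\medskip
We record some estimates for generic pairs in type $C$. There are $\ll q^{u-u'}$ modules $N$ with given $u,u'$, and $|N|=q^{u+u'}$. So the four values $Q(e_1),Q(e_2),Q(f_1),Q(f_2)$ can be chosen in $\ll q^{5u+3u'}$ ways. Also $\ell(Q)\le2u+2c$.

The Levi factor $\GL_2(\OO)$ is transitive on the generating pairs of $N$. In bounding orbits we may thus assume that $Q(e_1)$ and $Q(e_2)$ generate the two cyclic factors, so that $\ell(Q(e_1))\ge2u-1$. Scaling $e_2$ by a unit congruent to $1$ modulo $t^{u'}$ fixes $Q|_\Lambda$. Hence, writing $x^+=\max(x,0)$,
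\begin{equation}\label{levi}
|\GL_2(\OO)\cdot(Q|_\Lambda,\beta)|\gg q^{2u+2u'+(j-u')^+}.
\end{equation}
Finally, if $X\in Z$ fixes $Q$, then
\begin{equation}\label{fixQ}
X_{1l}^2Q(e_1)+X_{2l}^2Q(e_2)+\tau X_{ll}=0\qquad(l=1,2).
\end{equation}

\begin{claim}
$M_2$ decays.
\end{claim}
As $B_2=C_2$, we use the description in type $C$. The form $B$ has five coordinates: $\beta$, $B(e_1,f_2)$, $B(e_2,f_1)$, $B(f_1,f_2)$ and the invariant $\sigma=B(e_1,f_1)+B(e_2,f_2)$. Put $w=\ell(\sigma)\le j$ and $i=\ell(\tau)$. The number of generic pairs $\xi$ with given parameters is $\ll q^a$, where
\[
a=5u+3u'+i+4j+w .
\]
Suppose that $X\in Z$ fixes $\xi$. The coordinates $B(e_1,f_2)$ and $B(e_2,f_1)$ give $X_{11}\equiv X_{22}\equiv0\bmod t^j$. The coordinate $B(f_1,f_2)$ then gives $X_{12}^2\beta+X_{12}\sigma=0$. Choose $X_{22},X_{12},X_{11}$ in this order. By \eqref{quad} and \eqref{fixQ}, they lie in sets of volume $\ll q^{-j}$, $\ll q^{-\max(u,w)}$ and $\ll q^{-A}$, where $A=\max(j,u,i)$. Together with \eqref{levi}, this bounds the contribution of these pairs by $\ll q^E$, where
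\[
E=-|u-w|-|u'-j|-(A-j)-(A-i).
\]
Thus $E<0$ unless all five parameters are equal.

For a second bound we use the Lie algebra. The long root vectors move $Q$ through $q^{4i}$ values. The ideal $\ii$ kills $Q$. It is a Heisenberg algebra, and $B$ takes the value $\sigma$ on its central generator, so it moves $B$ through $q^{4w}$ values. By Lemma \ref{decay} iv) the contribution is also $\ll q^{E'}$, where $E'=a-8i-8w$. When all parameters equal $j$, we have $E'=-2j$.

Both $E$ and $E'$ are continuous and homogeneous in the parameters. Therefore $\min(E,E')\le-\delta\max(j,u,i)$ for some $\delta>0$, and the claim follows.

\begin{claim}
$M_n$ decays for $n\ge3$.
\end{claim}
Let $G'$ be the factor of rank $n-2$ of the Levi subgroup, and $K'=G'(\OO)$. Since $\ell(\beta)=j$, inequality \eqref{slice} applies to the block $B|_{\Lambda\times V'}$, with $e=4n-8$. Normalize $B$ by $B(e_3,f_3)=0$. An element $\xi\in X_0$ consists of three parts:
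\begin{itemize}
\item its restriction $\xi'\in M_{n-2}^\vee$, which determines $\tau$, respectively $\lambda(z)$;
\item the restriction $B_-$ of $B$ to $\langle f_1,f_2\rangle\times V'$, which takes $q^{je}$ values;
\item six coordinates of $B$, and the values of $Q$ or $\lambda$ at $e_1,e_2,f_1,f_2$.
\end{itemize}
On $X_0$ the group $Z$ fixes $\xi'$ and $B_-$. Suppose that the third part takes $\ll q^a$ values and that $|H\xi|\gg q^b|K'(\xi',B_-)|$. The torus of $G'$ gives $|K'B_-|\gg q^{\ell(B_-)/2}$. Hence
\[
|K'(\xi',B_-)|^{-2}\ll|K'\xi'|^{-2+2\varepsilon}q^{-\varepsilon\ell(B_-)} .
\]
By induction, Lemma \ref{decay} iii) and \eqref{slice}, the contribution is $\ll q^{a-2b-\varepsilon j}$ for some small $\varepsilon>0$.

We now compute $a$ and $b$. An element of $Z$ which fixes the class of $B$ fixes the normalized form, because it is trivial on $V'$. The coordinates $B(e_i,f_l)$ then force $X\equiv0\bmod t^j$.

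In type $C$ we have $a=5u+3u'+6j$. Choosing $X_{11}$ last and using \eqref{fixQ}, the stabilizer of $\xi$ in $Z$ has volume $\ll q^{-2j-\max(j,u)}$. With \eqref{levi} we may take
\[
b=2u+2u'+(j-u')^++2j+\max(j,u),\quad\text{so}\quad a-2b=-|u-j|-|u'-j| .
\]

In type $B$ put $u=\ell(\lambda)$, so that $a=4u+6j$. The Levi factor $\SL_2(\OO)$ moves $\lambda|_\Lambda$ through $\gg q^{2u}$ values, and we may assume that $\lambda(e_2)=0$. A long coroot that scales $e_2$ and $e_3$ fixes $\lambda|_\Lambda$ and moves $\beta$ through $\gg q^j$ values. In the stabilizer of $\xi$ in $Z$, each of $a_1,a_2$ lies in a set of volume $\ll q^{-j/2}$. Given these, $X_{12}$ is determined modulo $t^j$ by $B$, and modulo $t^u$ by $\lambda(f_2)$. So we may take
\[
b=2u+2j+\max(j,u),\quad\text{so}\quad a-2b=-2(u-j)^+ .
\]

In both types the contribution is $\ll q^{-\varepsilon\max(j,u)}$, while $\ell(\xi)\le2\max(j,u)+O(1)$. This proves the claim, and with it the theorem.
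\end{proof}

\section{CSP and Representation Growth of Arithmetic Groups}

We return to the $k$-group $G$. If $C$ is finite, then $\widehat\Gamma$ and $G(\widehat\OO_S)=\prod_{v\notin S}G(\OO_v)$ have isomorphic open subgroups. So the last assertion of Theorem \ref{A} follows from the others. We need an estimate for each local factor, and a uniform estimate for almost all of them.

\begin{lemma}\label{uniform}
There is $c$ such that $\zeta_{G(\OO_v)}(2)\le1+cq_v^{-1}$ for almost every $v$.
\end{lemma}
\begin{proof}
Let $G_0$ be the split group of the same type over $\overline\F_p$, and let $\delta$ be as in Theorem \ref{split}. Let $E$ be a prime divisor on a smooth birational model $Y'$ of $G_0^2$, with log discrepancy $A(E)$. Choose a large $q$ and a general $\F_q$-point of $E$. Consider the $\F_q[[t]]$-points of $Y'$ which reduce to this point and meet $E$ to order $j$. By change of variables, their image in $G_0^2$ has volume $\gg q^{-jA(E)}$. On this image $|\Delta|\le q^{-j\ord_E\Delta}$. Letting $j\to\infty$, Theorem \ref{split} gives $A(E)\ge(1+\delta)\ord_E\Delta$.

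So the log canonical threshold of $\Delta$ is at least $1+\delta$. By Zhu's extension of Musta\c{t}\u{a}'s formula to positive characteristic \cite[Theorem B]{Zh}, this threshold is the infimum of $c_i/i$. Here $c_i$ is the codimension of $\{\Delta=0\}$ in the variety $G_0^2(\overline\F_p[t]/t^i)$. Hence $c_i\ge i+\lceil\delta i\rceil$.

For almost every $v$, the group $G$ is semisimple over $\OO_v\cong\F_q[[t]]$, where $q=q_v$, and it splits over an unramified extension. So the solutions of $\Delta=0$ in $G^2(\OO_v/t^i)$ are the rational points of an $\F_q$-variety of codimension $c_i$. This variety is defined in $O(i)$ variables by equations of bounded degree. By Bézout's theorem, $\vol\{|\Delta|\le q^{-i}\}\le\kappa^iq^{-c_i}$, with $\kappa$ independent of $i$ and $v$. For large $q$ we obtain
\[
\int_{|\Delta|<1}|\Delta|^{-1}\le\sum_{i\ge1}\kappa^iq^{-\lceil\delta i\rceil}=O(q^{-1}).
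\]
Finally, let $r$ be the absolute rank of $G$. For large $q$, the group $G(\F_v)$ has $O(q^r)$ irreducible characters \cite{LP}, and the nontrivial ones have degree at least a constant times $q^r$ \cite{LS}. So $\zeta_{G(\F_v)}(2)=1+O(q^{-r})$, and Lemma \ref{comm} ii) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Fix $v$. Let $E$ be a finite extension of $k_v$ which splits $G$ and has a large residue field. Let $G(\OO_E)$ refer to the Chevalley model, and put $K=G(k_v)\cap G(\OO_E)$. By Theorem \ref{split} and Lemma \ref{descent} below, $|\Delta|^{-1}$ is integrable on $K^2$. Lemma \ref{comm} i) gives $\zeta_K(2)<\infty$. The same then holds for every compact open subgroup of $G(k_v)$.

For almost every $v$, Lemma \ref{uniform} shows that each nontrivial irreducible representation of $G(\OO_v)$ has dimension at least $(q_v/c)^{1/2}$. So for $s>2$,
\[
\zeta_{G(\OO_v)}(s)-1\le\frac c{q_v}\Bigl(\frac c{q_v}\Bigr)^{(s-2)/2}=\Bigl(\frac c{q_v}\Bigr)^{s/2}.
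\]
Since $\sum_vq_v^{-s/2}$ converges, so does $\prod_{v\notin S}\zeta_{G(\OO_v)}(s)$.

In type $A_1$ we have $G(\F_v)=\SL_2(\F_v)$ for almost every $v$. This group has at least $q_v$ nontrivial irreducible characters, all of degree at most $q_v+1$. As $\sum_vq_v^{-1}$ diverges, the product diverges at $s=2$.
\end{proof}

\subsubsection*{Auxiliary results}

It remains to prove the descent lemma. Measuring a valuation by Jacobians, as we do below, is an idea close to Temkin's Kähler seminorm \cite{Te}.

\begin{lemma}\label{descent}
Let $Y$ be a smooth irreducible affine $k$-variety of dimension $n$, and let $f=(f_1,\dots,f_s)$ be regular functions on it. Let $F=k_v$, let $E/F$ be a finite extension, and let $\Omega_E\subseteq Y(E)$ be compact open. Put $\Omega=\Omega_E\cap Y(F)$. If $|f|_E^{-c_0}$ is integrable on $\Omega_E$, then $|f|_F^{-c}$ is integrable on $\Omega$ for every $0<c<c_0$. Here both absolute values are normalized.
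\end{lemma}
\setcounter{claim}{0}
\begin{proof}
Write $|\cdot|$ for the extension of $|\cdot|_F$ to $E$, so that $|\cdot|_E=|\cdot|^{[E:F]}$. The statement is local. So we may assume that regular functions $x_1,\dots,x_n$ identify $\Omega_E$ with a unit polydisc centred in $F^n$, on which the $f_i$ are convergent power series.

If the conclusion fails, there are $c<c_0$ and $\epsilon_\nu\to0$ such that
\[
S_\nu=\{y\in\Omega:|f(y)|\le\epsilon_\nu\}
\]
has volume at least $\epsilon_\nu^c$. Let $L=k(Y)$, a countable field. For $g\in(L^\times)^n$ put
\[
\lambda(g)=\frac{\det(\partial g_i/\partial x_j)}{g_1\cdots g_n}.
\]

\begin{claim}
After passing to a subsequence, there are points $y_\nu\in S_\nu$ such that
\[
w(h)=\lim_\nu\frac{\log|h(y_\nu)|}{\log\epsilon_\nu}
\]
exists and is finite for each $h\in L^\times$, and $w(\lambda(g))\ge-c$ for each $g$.
\end{claim}
A nonzero regular function is algebraic over $k(x)$, so it divides a nonzero polynomial in $x$. The sublevel sets of a nonzero polynomial have volume bounded by a positive power of the level. Hence for each $h\in L^\times$ there is $A$ such that $\epsilon^A\le|h|\le\epsilon^{-A}$ outside a subset of $\Omega$ of volume $o(\epsilon^c)$.

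Let $\lambda(g)\ne0$. The fibres of $g$ in its étale locus have bounded cardinality. By change of variables, the integral of $|\lambda(g)|$ over the set where all $|g_i|$ lie in $[\epsilon^A,\epsilon^{-A}]$ is $O(|\log\epsilon|^n)$. So for each $\eta>0$ we have $|\lambda(g)|\le\epsilon^{-c-\eta}$ outside a set of volume $o(\epsilon^c)$. There are countably many conditions to impose, and a diagonal argument proves the claim.

\medskip
The function $w$ is a real valuation of $L$. It is trivial on $k$, and $w(x_j)\ge0$ and $w(f_i)\ge1$. Fix $\eta>0$ and choose $g$ such that $w(\lambda(g))$ is within $\eta$ of its infimum. Then $L/k(g)$ is finite and separable. So there is a unique $k$-algebra homomorphism
\[
L\to L[[T_1,\dots,T_n]],\qquad h\mapsto\sum_{\mathbf b}\tau_{\mathbf b}(h)T^{\mathbf b},
\]
with constant term $h$ and with $g_i\mapsto g_i(1+T_i)$.

\begin{claim}
$w(\tau_{\mathbf b}(h))\ge w(h)-\kappa|\mathbf b|\eta$ for all $h$ and $\mathbf b$, where $\kappa=(n+1)p$.
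\end{claim}
Let $g_0=t\in k$ be a uniformizer at $v$. Then $g_0,\dots,g_n$ is a $p$-basis of $L$. Put $D_i=g_i\,\partial/\partial g_i$ for $0\le i\le n$.

For $i\ge1$, replacing $g_i$ by $h$ multiplies $\lambda(g)$ by $D_ih/h$. The choice of $g$ gives $w(D_ih)\ge w(h)-\eta$. For $i=0$ we use the derivation $\partial=t\,d/dt$ of $F=\F_{q_v}((t))$, which satisfies $|\partial a|\le|a|$. For large $\nu$, the chain rule gives
\[
\partial\bigl(h(y_\nu)\bigr)=(D_0h)(y_\nu)+\sum_{i=1}^n(D_ih)(y_\nu)\,\frac{\partial(g_i(y_\nu))}{g_i(y_\nu)} .
\]
So $w(D_0h)\ge w(h)-\eta$ as well.

The decomposition $L=\bigoplus_{0\le a_i<p}L^pg^{\mathbf a}$ diagonalizes the $D_i$. Its projections are polynomials over $\F_p$ in the $D_i$, of degree at most $(n+1)(p-1)$. They therefore lower $w$ by at most $(n+1)(p-1)\eta$. Apply this to the $p$-th roots of the coefficients, and iterate. We find that the projections for
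\[
L=\bigoplus_{0\le a_i<p^e}L^{p^e}g^{\mathbf a}
\]
lower $w$ by at most $(n+1)(p^e-1)\eta$. Given $\mathbf b\ne0$, choose $e$ with $|\mathbf b|<p^e\le p|\mathbf b|$. Then $\tau_{\mathbf b}$ is $L^{p^e}$-linear and multiplies each $g^{\mathbf a}$ by an integer. The claim follows.

\medskip
Fix an integer $N\ge1/\eta$, and choose $\theta_\nu\in F$ with $|\theta_\nu|$ comparable to $\epsilon_\nu^{(\kappa+2)\eta}$. Define a polynomial map by
\[
\varphi_\nu(T)=\sum_{|\mathbf b|\le N}\tau_{\mathbf b}(x)(y_\nu)\,(\theta_\nu T)^{\mathbf b}.
\]
Let $\nu$ be large. By Claim 2, the coefficients of $\varphi_\nu$ in degree $b\ge1$ have absolute value at most $\epsilon_\nu^{b\eta}$. So $\varphi_\nu$ maps $\OO_E^n$ into $\Omega_E$.

The coefficients of $f_i\circ\varphi_\nu$ in degree at most $N$ are $\tau_{\mathbf b}(f_i)(y_\nu)\theta_\nu^{|\mathbf b|}$. They have absolute value at most $\epsilon_\nu$, by Claim 2 and because $y_\nu\in S_\nu$. The coefficients in higher degree are $O(\epsilon_\nu^{N\eta})$. Thus $|f|=O(\epsilon_\nu)$ on $\varphi_\nu(\OO_E^n)$. By hypothesis, this set has volume $O(\epsilon_\nu^{[E:F]c_0})$.

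On the other hand, the Jacobian of $\varphi_\nu$ at $0$ is $\theta_\nu^n/\lambda(g)(y_\nu)$. By Claim 1 its absolute value is at least $\epsilon_\nu^{c+n(\kappa+2)\eta+o(1)}$. The Jacobian is a polynomial of bounded degree. So it has at least this size, up to a constant, on a subset of $\OO_E^n$ of volume bounded below. The fibres of $\varphi_\nu$ in this subset have at most $N^n$ points. Hence
\[
\vol\varphi_\nu(\OO_E^n)\ge\epsilon_\nu^{[E:F](c+n(\kappa+2)\eta+o(1))}.
\]
It follows that $c_0\le c+n(\kappa+2)\eta$, which is false for small $\eta$.
\end{proof}

\end{document}
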